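\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\bar g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bd}{\bar\partial}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}

\title{\textsf{An asymptotically free quantum field\\ on the degenerate Moyal space}}
\author{Claude}
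\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an interacting complex scalar field on the four-dimensional Moyal space with commuting time, at finite non-commutativity and without ultraviolet or volume cut-off. The action is the self-dual $\phi^{\star4}$ action at small negative coupling, stabilised at large fields by a term which vanishes to all orders in the coupling. The measure is reflection positive, so it defines a quantum theory with a positive Hamiltonian on a non-commutative Minkowski space. The theory is asymptotically free and interacts at every scale.
\end{abstract}

\section{Motivations}

Grosse and Wulkenhaar made the $\phi^4$ model on Moyal space renormalisable by adding a harmonic potential \cite{GW1}. At the self-dual point its beta function vanishes \cite{DGMR} and its planar limit is solvable \cite{GW2}. Its two-dimensional version has been constructed \cite{Wa,SWW}. In these models the interaction is non-local in time, which blocks the usual route to a Hilbert space and a Hamiltonian.

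Grosse and Vignes-Tourneret \cite{GV} considered the \emph{degenerate} Moyal space, where time and one space coordinate commute. They proved renormalisability to all orders and proposed their model as a way towards non-commutative Minkowski space. Its one-loop flow was computed in \cite{GWo,dG}, and conditions for a Wick rotation were given in \cite{GLLV}. The question behind these works is whether an interacting \emph{quantum theory} exists on this space once the cut-off is removed. We give a positive answer.

Let us explain where such a theory can be found. Let $\lambda$ be the quartic coupling and $Z$ the coefficient of the kinetic term in the non-commutative directions. At the self-dual point $\lambda/Z^2$ does not run at one loop, which is the fixed point observed in \cite{GWo}. However $Z$ runs, and the expansion parameter is $g=\lambda/Z$. In the logarithmic scale $s$ it obeys $\partial_sg=g^2/4\pi$ at one loop. This indicates a Landau pole for $g>0$ and asymptotic freedom for $g<0$, as in the commutative case \cite{Sy}. In that case the positive coupling theory is trivial \cite{AD}. The negative coupling theory has been constructed in the planar limit \cite{tH,Ri} and with a hierarchical propagator \cite{GK}. The difficulty, pointed out in \cite{GK}, is to reconcile the negative sign with reflection positivity.

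On Moyal space the fluctuations at a given scale form a large random matrix. This has two consequences. First, their operator norm is sharply concentrated. One can therefore put a wall at large fields, at every scale, which is local in time and almost never felt. Second, the wall confines the field to a region where the expansion of the effective action converges, because contractions which raise the genus are suppressed. No cluster expansion is then needed.

We use Polchinski's equation \cite{Po}, with the self-energy absorbed in the propagator as in \cite{We}; see \cite{Du} for a non-perturbative use of this equation for fermions. The convergence of planar expansions goes back to \cite{tH,Ri}, and for matrix integrals see \cite{GMS}. The passage from an approximate effective action to the measure follows the stochastic control approach of \cite{BG,GM,BBD}. To our knowledge the result is the first construction of a just renormalisable scalar model with a positive Hamiltonian on a four-dimensional non-commutative space.

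Section \ref{sec:def} contains the definitions and the main result. The power counting is done in section \ref{sec:pc} and the renormalisation in section \ref{sec:ren}. The cut-offs are removed in section \ref{sec:lim}, and section \ref{sec:concl} lists what remains open.

\section{Definition of the model}\label{sec:def}

\subsection{Main result}

The coordinates $x=(x_0,x_1)$ commute, $x_0$ is the Euclidean time, and $[y^1,y^2]=i\theta$. We take the complex orientable version of the model of \cite{GV}, as in \cite{WW}, at the self-dual point:
\[
\int d^2x\,d^2y\,\Big[\bar\phi\Big(-\Delta_x+Z\big(-\Delta_y+\tfrac{4}{\theta^2}y^2\big)+M\Big)\phi+\pi\theta\lambda\,\bar\phi\star\phi\star\bar\phi\star\phi\Big].
\]
Choose units in which $\theta=4$. In the suitably normalised matrix basis, the field is a complex matrix $(\phi_{ab}(x))_{a,b\ge0}$ and the action is
\begin{equation}\label{eq:action}
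\int d^2x\,\Tr\Big[\partial_\mu\phi^*\partial_\mu\phi+Z\phi^*(E\phi+\phi E)+M\phi^*\phi+\frac\lambda2(\phi^*\phi)^2\Big],
\end{equation}
where $E$ is diagonal with entries $E_a=a+\frac12$. Schwartz functions of $y$ correspond to rapidly decreasing matrices. A \emph{multiplier} is a function $F$ of $\xi=(p_0,p_1,e,e')\in\R^4$. It multiplies the \emph{mode} $\hat\phi_{ab}(p)$ by $F(p,E_a,E_b)$.

The renormalised coupling will be $-\eps$, with $\eps>0$ small. For $s\ge0$ put
\begin{equation}
\bg_s=\frac{\eps}{1+\eps s/4\pi},\qquad N_s=\frac{e^s}{4},\qquad \Lambda_s^2=\frac{\bg_s}{\eps}N_s .
\end{equation}
Fix a smooth non-increasing function $f$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
\[
\chi_s(\xi)=f(p_1^2/\Lambda_s^2)\,f(e/N_s)\,f(e'/N_s).
\]
This cut-off does not involve $p_0$. It satisfies $\chi_{s+1}\chi_s=\chi_s$, and $\chi_0$ vanishes on all modes. Let
\[
n=\lceil\eps^{-1/80}\rceil,\qquad n_s=n+\lceil s\rceil,\qquad R=\eps^{-1/40}.
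\]
The \emph{stabiliser} is $\sum_{j\ge1}\int d^2x\,W_j(x)$, where
\begin{equation}\label{eq:W}
W_j=\Tr\Big(\frac{(\chi_j\phi)^*(\chi_j\phi)}{R^2N_j}\Big)^{2n_j}.
\end{equation}
It does not depend on any cut-off. The coefficient $R^{-4n_j}=\eps^{n_j/10}$ vanishes faster than any power of $\eps$.

Let $J\in\mathbb N$ and let $\T$ be the square torus of side $L\geq1$. Given bare parameters $Z_+>0$, $\lambda_+$ and $M_+$, let $\gamma_{J,L}$ be the complex Gaussian measure on $\T$ with covariance $\chi_J/K_+$, where $K_+=p^2+Z_+(e+e')$. The regularised model is the probability measure $\mu_{J,L}\propto e^{-V}\gamma_{J,L}$ with
\begin{equation}\label{eq:V}
V=\int_\T d^2x\,\Big[M_+\Tr\phi^*\phi+\frac{\lambda_+}2\Tr(\phi^*\phi)^2+\sum_{j\ge1}W_j\Big].
\end{equation}
The term $W_{J+1}$ makes $V$ bounded below. We extend the fields periodically to $\R^2$.

\begin{thm}\label{thm:main}
For all sufficiently small $\eps>0$ there are bare parameters, depending on $J$ and with $\lambda_+<0$, and a sequence $J,L\to\infty$ along which $\mu_{J,L}$ and all its moments converge to those of a probability measure $\mu$ on $\mathcal S'(\R^4)$. It has the following properties.
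\begin{enumerate}
\item The measure $\mu$ is invariant under translations of $x$ and under $\phi\mapsto u\phi v$ for diagonal unitary $u,v$. The fields $\chi_j\phi$ are continuous in $x$, and $\mu$ is reflection positive in $x_0$.

\item There are running parameters $g_s<0$ and $Z_s>0$, with $g_0=-\eps$, $Z_0=1$ and
\begin{equation}\label{eq:running}
-\frac1{g_s}=\frac1\eps+\frac s{4\pi}+O\big(\log(2+\eps s)\big),\qquad Z_s=\big(1+O(\eps)\big)\frac{\bg_s}{\eps},
\end{equation}
which govern the correlations at every scale $s\ge0$ in the following sense. Fix $K\ge8$ and real $h_1,\dots,h_4\in\mathcal S(\R^2)$ with compactly supported Fourier transforms. Put $h_i^s(x)=\Lambda_s^2h_i(\Lambda_sx)$ and $C_{ab}=(-\Delta_x+Z_s(E_a+E_b))^{-1}$. Let $A_1,\dots,A_4\subset\{a:N_s\le E_a\le KN_s\}$ satisfy $A_1\cap A_3=A_2\cap A_4=\emptyset$. Then, with sums over $a\in A_1$, $b\in A_2$, $c\in A_3$, $d\in A_4$,
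\begin{equation}\label{eq:two}
\sum_{a,b}\E_\mu\big[\phi_{ab}(h_1^s)\overline{\phi_{ab}(h_2^s)}\big]=\sum_{a,b}\int h_1^s\,C_{ab}h_2^s+O\big(\eps^{-1/10}\bg_sN_s^2\big),
\end{equation}
\begin{multline}\label{eq:four}
\sum_{a,b,c,d}\E_\mu\big[\phi_{ab}(h_1^s)\overline{\phi_{cb}(h_2^s)}\phi_{cd}(h_3^s)\overline{\phi_{ad}(h_4^s)}\big]\\
=-g_sZ_s\sum_{a,b,c,d}\int d^2x\,(C_{ab}h_1^s)(C_{cb}h_2^s)(C_{cd}h_3^s)(C_{ad}h_4^s)+O\big(\eps^{-1/5}\bg_s^2N_s^3\big).
\end{multline}
The implied constants depend only on $f$, $K$ and the $h_i$.

\item The stabiliser is negligible: $\sum_{j\ge1}\E_\mu W_j(0)\le\eps^{n/20}$.
\end{enumerate}
\end{thm}

By the first item, the Osterwalder--Schrader construction \cite[\S6.1]{GJ} gives a Hilbert space, a vacuum, a Hamiltonian $H\ge0$ and commuting time-zero fields. The operators $e^{itH}(\chi_j\phi)(0,x_1)e^{-itH}$ define the field on the degenerate Moyal--Minkowski space.

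The left side of \eqref{eq:four} is a connected function, since all pairings vanish by symmetry. Take the $h_i$ equal to a fixed non-zero function $h\ge0$, and take $|A_i|$ of order $N_s$. The main term is then of order $\bg_sN_s^3$ and dominates the error. So the theory interacts at every scale, through the Moyal vertex and with a logarithmically vanishing coupling.

The stabiliser is part of the definition of the model. It is non-local in $x_1$ and not invariant under rotations of the $x$-plane. We do not claim exact boost invariance, although the leading terms in \eqref{eq:two} and \eqref{eq:four} have this symmetry.

\subsection{Multiscale analysis}

We omit the index $s$ when no confusion can arise, and we write $\dot F=-\partial_sF$. The letter $C_0$ denotes constants which depend only on the cut-off functions. The letter $C$ and the symbol $O$ may also depend on two parameters $\eta$ and $C_1$, which are fixed before $\eps$. No constant depends on $\eps$, $s$, $J$ or $L$ unless we say so.

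For $\gamma=(u,\alpha,\beta)\in\R^2\times\R\times\R$ put
\[
|\gamma|_s=\Lambda|u|+N|\alpha|+N|\beta|,\qquad [\gamma]_s=\min(1,|\gamma|_s)^{1/4}.
\]
The multiplier $e^{i\gamma\cdot\xi}$ maps a field $\psi$ to $\psi^\gamma(x)=e^{i\alpha E}\psi(x+u)e^{i\beta E}$. Let
\[
\cB_s=\{\xi:\ p_1^2\le3\Lambda^2,\ -N/8\le e,e'\le3N\},\qquad P_s=p_0^2+\Lambda^2 .
\]
At most $5N$ of the $E_a$ are less than or equal to $3N$. Let $\cA_s$ be the Banach algebra of functions on $\cB_s$ of the form $\int e^{i\gamma\cdot\xi}\nu(d\gamma)$, with norm $\inf\int(1+|\gamma|_s)^4|\nu|(d\gamma)$. A fixed smooth function of $(p_1/\Lambda,e/N,e'/N)$ has bounded norm. The functions $\Lambda^2/P$, $\Lambda p_\mu/P$ and $p_\mu p_\nu/P$ have norm at most $C_0$.

Define $\tilde\chi_s$ like $\chi_s$, with $f$ replaced by a smooth function equal to $1$ on $[-\frac1{16},2]$ and supported in $(-\frac18,3)$. Multiplication by $\tilde\chi_s$ extends an element of $\cA_s$ to $\R^4$, with comparable norm. A \emph{propagator of norm at most $A$} is a multiplier
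\begin{equation}\label{eq:prop}
S=\frac{\tilde\chi^2\,\mathsf a}{P}=\Lambda^{-2}\,\mathsf a\,\bar{\mathsf h}\,\mathsf h,\qquad\|\mathsf a\|_{\cA_s}\le A,\qquad\mathsf h=\frac{\Lambda\tilde\chi}{\Lambda+ip_0}.
\end{equation}

\subsection{Multi-trace vertices}

A \emph{shape} is a list $\mathbf k=(k_1,\dots,k_b)$ of positive integers, taken up to order. Its \emph{degree} is $k=\sum k_i$. It stands for the polynomial $\int d^2x\prod_i\Tr(\psi\psi^*)^{k_i}$, which has $2k$ \emph{slots}. Each slot $l$ carries a label $\xi_l=(p_l,e_l,e_l')\in\R^4$. The momenta add up to zero, and $e'_l=e_{l+1}$ cyclically in each trace.

A \emph{vertex} is a continuous function of the labels, symmetrised under relabelling of the slots. It defines a polynomial in $\psi$ by insertion in momentum space and in the matrix basis. We write $\cV=\int\Tr(\psi^*\psi)^2$, and $U_k$ for the part of degree $k$ of a sum of vertices $U$. A vertex of degree one is a multiplier $v$, with polynomial $\langle\psi,v\psi\rangle$, where $\langle\psi,\psi'\rangle=\int\Tr\psi^*\psi'$. The gradient $\bd$ is defined by $\delta U=2\,\mathrm{Re}\langle\bd U,\delta\psi\rangle$.

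We need three operations on vertices.
\begin{itemize}
\item The \emph{loop} $\cL_SU$ is the sum of all contractions by $S$ of a $\psi$-slot with a $\psi^*$-slot of $U$. The loop momentum is integrated over $\R^2$. Two slots in the same trace split it in two. An empty trace is a closed face, whose label is summed over the $E_a$. Two slots in different traces merge them.
\item The \emph{tree} $\cT_S(U,U')=\langle\bd U,S\,\bd U'\rangle$ joins a trace of $U$ to a trace of $U'$.
\item The operation $\cM_mU=2\,\mathrm{Re}\langle m\psi,\bd U\rangle$ applies the multiplier $m$ to each slot in turn.
\end{itemize}
Our sums of vertices will be real, and invariant under the changes of labels induced by $x\to-x$, $\psi\to\psi^T$ and $\psi\to\bar\psi$. They define real polynomials. In degree one they are the real multipliers which are even in $p$ and symmetric in $e,e'$. When $S$ and $m$ are of this kind, $\cL_SU$, $\cT_S(U,U)$ and $\cM_mU$ stay in this class.

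\section{Power counting}\label{sec:pc}

\subsection{Norms}

\begin{defn}[Atoms]
An \emph{atom} is a function
\[
a=\prod_le^{i\gamma_l\cdot\xi_l}\prod_{l\in\mathsf I}\big(e^{ih_l\cdot\xi_l}-1\big),
\]
where $\mathsf I$ is a set of slots, called \emph{differenced}. Its size and its weight are
\[
d=\Lambda\,\mathrm{diam}\{u_l\}+N\sum_l(|\alpha_l|+|\beta_l|)+\sum_{l\in\mathsf I}|h_l|_s,\qquad \mathrm{wt}_s(a)=(1+d)^4\prod_{l\in\mathsf I}[h_l]_s .
\]
For a vertex $v$, let $|v|_s$ be the infimum of $\int\mathrm{wt}_s(a)|\nu|(da)$ over all representations $v=\int a\,\nu(da)$.
\end{defn}

For each shape this defines a Banach space, and the norms for different $s$ are equivalent. Let $\eta>0$ be a small constant and put $\rho_s^2=\eta/\bg_s$. For $U=\sum_{\mathbf k}U^{\mathbf k}$ define
\begin{equation}\label{eq:norm}
\|U\|_s=\sum_{\mathbf k}\omega_s(\mathbf k)|U^{\mathbf k}|_s,\qquad
\omega_s(\mathbf k)=\frac{k^3}{\Lambda^2N^2\rho^2}\prod_{i=1}^b\frac{N(\rho^2N)^{k_i}}{(k_i+1)^2}.
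\end{equation}
In particular $\omega(1)=1/4\Lambda^2$ and $\omega(2)=8\rho^2N/9\Lambda^2$.

Call $U$ \emph{irrelevant} if it has only degrees $k\ge2$ and its vertex of shape $(2)$ vanishes at the origin. For such $U$, define $\|U\|_s^\circ$ like $\|U\|_s$, but allow in shape $(2)$ only atoms with $\mathsf I\ne\emptyset$. Clearly $\|U\|_s\le\|U\|_s^\circ$.

\begin{lemma}[Power counting]\label{lem:pc}
Let $S$ be a propagator of norm at most $A$. Let $m=\int e^{i\gamma\cdot\xi}\nu(d\gamma)$ with $\int(1+|\gamma|_s)^4|\nu|\le A$. For $k,k'\ge2$,
\begin{align}
\|\cL_SU_k\|_s&\le C_0A\,\rho^{-2}\,k\,(1+k^3N^{-2})\,\|U_k\|_s,\label{eq:loop}\\
\|\cT_S(U_k,U'_{k'})\|_s&\le C_0A\max(k,k')\,\|U_k\|_s\|U'_{k'}\|_s,\label{eq:tree}\\
\|\cM_mU_k\|_s&\le2Ak\,\|U_k\|_s.\label{eq:mult}
\end{align}
If $c$ is the value at the origin of the vertex of shape $(2)$ of $U_2$, then $\|U_2-c\cV\|_s^\circ\le C_0\|U_2\|_s$. If $U_k$ is irrelevant and $s\le r$, then
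\begin{equation}\label{eq:damp}
\|U_k\|_s^\circ\le e^{-k(r-s)/20}\|U_k\|_r^\circ .
\end{equation}
\end{lemma}

For a random matrix field $\psi$ on $\T$, let $\|\psi\|_q$ be the $L^q$ norm of the operator norm of $\psi(x)$, with respect to $\E\otimes L^{-2}d^2x$. Put
\[
\tn{\psi}_{s,q}=\|\psi\|_q+\sup_{h\neq0}\frac{\|\psi^h-\psi\|_q}{[h]_s}.
\]

\begin{lemma}[Evaluation]\label{lem:ev}
Suppose that the modes of $\psi$ lie in $\cB_s$ and that $\tn\psi_{s,q}\le X\sqrt N$. Then
\begin{align}
L^{-2}\,\E|U_k(\psi)|&\le\Lambda^2N^2\rho^2\,(C_0X/\rho)^{2k}\,\|U_k\|_s&&\text{if }2k\le q,\label{eq:ev1}\\
\|\mathsf h\,\bd U_k(\psi)\|_{q'}&\le\Lambda^2\sqrt N\rho\,(C_0X/\rho)^{2k-1}\,\|U_k\|_s&&\text{if }2kq'\le q.\label{eq:ev2}
\end{align}
These bounds still hold if the factor $(1+d)^4$ is omitted from the weights.
\end{lemma}

\subsection{Proof (1/2): contractions}

We start with a remark on differences. Let $\Phi$ map $\R^4$ to a Banach space and let $y\ge1$. Suppose that $\|\Phi(\gamma)\|$ and the local Lipschitz constant of $\Phi$ at $\gamma$ for $|\cdot|_s$ are both at most $A(y+|\gamma|_s)^4$. Since $\min(1,|h|_s,|h'|_s)\le[h]_s[h']_s$, the second difference satisfies
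\begin{equation}\label{eq:diff}
\|\delta_h\delta_{h'}\Phi(\gamma)\|\le C_0A\,(y+|\gamma|_s+|h|_s+|h'|_s)^4\,[h]_s[h']_s .
\end{equation}
The analogous bound holds for a single difference.

Write $S=\int e^{i\gamma\cdot\xi}\hat S(\gamma)d\gamma$. The kernel of $\tilde\chi^2/P$ is $e^{-\Lambda|u_0|}/2\Lambda$ times a Schwartz function of the other variables. This kernel and its Lipschitz constant are bounded by $C_0N^2(1+|\gamma|_s)^{-20}$. The kernel $\hat S$ is its convolution with a measure of weighted mass at most $2A$. Hence the translates $\Phi(\gamma)=\hat S(\cdot-\gamma)$ satisfy the hypothesis of \eqref{eq:diff}, with constant $C_0A$, for each of the two norms
\[
\Lambda^2\int(y+|\gamma'|_s)^4|F(\gamma')|\,d\gamma',\qquad\sup_u\int(y+N|\alpha|+N|\beta|)^4|F(u,\alpha,\beta)|\,d\alpha\,d\beta .
\]

Now contract two slots of atoms, and move their differences, if any, onto $\hat S$. Their phases $e^{i\alpha E}$, $e^{i\beta E}$ and those of $\hat S$ are passed to the neighbouring slots or to closed faces. Let $y-1$ be the total size of the atoms involved, without the terms $|h_l|_s$ of the two contracted slots.

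In a tree, the new atom has size at most $y-1+|\gamma'|_s$, where $\gamma'$ is the argument of $\hat S$. The first norm shows that the product of the weights is multiplied by at most $C_0A\Lambda^{-2}$. In a loop, $\hat S$ is evaluated at the difference of two positions, and the new size is at most $y-1+N|\alpha|+N|\beta|$. The second norm shows that the weight is multiplied by at most $C_0A$, times $5N$ for each closed face. It remains to count the contractions and to compare the factors $\omega$.

\paragraph{Splitting.} A trace with $2k_i$ slots splits into traces with $2l$ and $2(k_i-1-l)$ slots. Each $l\in\{0,\dots,k_i-1\}$ occurs $k_i$ times. The factor $5N$ of a closed face is five times the factor which \eqref{eq:norm} would give to a trace of length zero. The total cost for this trace is therefore at most
\[
C_0A\,\rho^{-2}k_i\sum_{l=0}^{k_i-1}\frac{(k_i+1)^2}{(l+1)^2(k_i-l)^2}\le C_0A\,\rho^{-2}k_i .
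\]

\paragraph{Merging.} Two traces of one vertex merge in $2k_ik_j$ ways. Each time $\omega$ is multiplied by at most $4\min(k_i,k_j)^2\rho^{-2}N^{-2}$. The sum over $i,j$ is at most $C_0A\rho^{-2}k^4N^{-2}$. With the previous bound this proves \eqref{eq:loop}.

\paragraph{Trees.} There are $kk'$ contractions, and the new shape $\mathbf k''$ satisfies
\[
\frac{\omega(\mathbf k'')}{\omega(\mathbf k)\omega(\mathbf k')}\le\Lambda^2\cdot4\min(k,k')^2\cdot\frac{(k+k')^3}{k^3k'^3}\le\frac{32\Lambda^2}{\min(k,k')} .
\]
This proves \eqref{eq:tree}. Shifting one slot by $\gamma$ increases the size by at most $|\gamma|_s$, which proves \eqref{eq:mult}.

\paragraph{Localisation.} Atoms with $\mathsf I\ne\emptyset$ vanish at the origin. For an atom of shape $(2)$ with $\mathsf I=\emptyset$, momentum conservation allows us to take $u_1=0$. Then
\[
a-1=\sum_l\Big(\prod_{l'<l}e^{i\gamma_{l'}\cdot\xi_{l'}}\Big)\big(e^{i\gamma_l\cdot\xi_l}-1\big)
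\]
is a sum of four atoms with $\mathsf I\neq\emptyset$ and of size at most $C_0d$. This gives the bound on $U_2-c\cV$.

\paragraph{Scaling.} The weights increase with $s$, and
\[
\partial_s\log\omega_s(\mathbf k)=b+k-3+k\bg_s/4\pi .
\]
For $k\ge2$ this is at least $k/3$, except for the shape $(2)$, where it is still positive. For that shape we use a differenced slot $l$. Both $|h_l|_s$ and $d$ grow at logarithmic rate at least $2/5$. If $|h_l|_s<1$, then $[h_l]_s$ grows at rate at least $1/10$. Otherwise $d\ge1$, and $(1+d)^4$ grows at rate at least $4/5$. This proves \eqref{eq:damp} and Lemma \ref{lem:pc}.\qed

\paragraph{Finite volume.} On $\T$, the true loop operator $\cL_S^L$ uses the kernel $\sum_{z\in\mathbb Z^2}\hat S(u+zL,\alpha,\beta)$, while the other two operations are unchanged. The integral of $|\hat S|$ over $\alpha,\beta$ is at most $C_0A(1+\Lambda|u|)^{-4}$, and the same holds for its Lipschitz constant. The terms $z\ne0$ thus add up to at most $C_0A(\Lambda L)^{-4}(1+\Lambda|u|)^4$. Consequently $\cL_S^L-\cL_S$ satisfies \eqref{eq:loop} with an extra factor $(\Lambda L)^{-4}$, if $(1+d)^4$ is omitted from the weights on the left side.

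\subsection{Proof (2/2): random fields}

In an atom, each slot contains $\psi^\gamma$, or $\psi^{\gamma+h}-\psi^\gamma$, or the adjoint of such a field. Its $L^q$ norm is at most $X\sqrt N$, times $[h]_s$ if it is differenced. Each trace is bounded by $5N$ times the product of the operator norms. H\"older's inequality gives
\[
L^{-2}\E|U^{\mathbf k}(\psi)|\le(5N)^b(X^2N)^k|U^{\mathbf k}|_s .
\]
Since $\prod_i5(k_i+1)^2\le20^k$, this proves \eqref{eq:ev1}. In the gradient, one of $k$ slots is removed and its trace is opened. If that slot is differenced, we move the difference onto $\mathsf h$. The kernel of $\mathsf h$ has bounded variation, so $\mathsf h\,(e^{ih\cdot\xi}-1)$ has a kernel of mass at most $C_0[h]_s$. The same computation then gives \eqref{eq:ev2}.\qed

\medskip
We record how to estimate these norms, for fields whose modes lie in $\cB_s$.
\begin{enumerate}
\item[(a)] The norm $\tn\cdot_{s,q}$ decreases with $s$. Elements of $\cA_s$ act boundedly for $\|\cdot\|_q$ and $\tn\cdot_{s,q}$. Also $\tn{\bar{\mathsf h}\psi}_{s,q}\le C_0\|\psi\|_q$, for any $\psi$.
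\item[(b)] Suppose that $\|\psi\|_q\le X$ and $\|\psi(\cdot+(t,0))-\psi\|_q\le X(\Lambda|t|)^{1/2}$ for all $t$. Then $\tn\psi_{s,q}\le C_0X$. Indeed, the increments in $u_1$ are controlled by Bernstein's inequality, and those in $\alpha,\beta$ by $E\le3N$.
\item[(c)] Let $Y$ be a random matrix of size at most $5N$. Suppose that $\langle v,Yv'\rangle$ is sub-Gaussian with constant $\varsigma$ for all unit vectors $v,v'$. A union bound over nets \cite[\S4.4]{Ve} bounds the $L^q$ norm of $\|Y\|$ by $C_0\varsigma(\sqrt N+\sqrt q)$. In particular, by (b), a centred Gaussian field with covariance at most $C/P_s$ satisfies
\begin{equation}\label{eq:gauss}
\tn\psi_{s,q}\le C(\sqrt N+\sqrt q).
\end{equation}
Here we used that its matrix elements have variance at most $C$, and that their time increments have variance at most $C\Lambda|t|$.
\end{enumerate}

\section{Renormalisation}\label{sec:ren}

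In this section we solve a truncated Polchinski equation for \eqref{eq:action}. The stabiliser plays no role here.

\subsection{The flow equation}

Put $s_+=J+1$. A \emph{trajectory} is a continuous function $s\mapsto(g_s,Z_s,M_s)$ on $[0,s_+]$, with $g$ and $Z$ Lipschitz, such that
\begin{equation}\label{eq:traj}
\frac{\bg}2\le-g\le2\bg,\quad\frac\bg2\le\eps Z\le2\bg,\quad|\dot g|\le C_1\bg^2,\quad\eps|\dot Z|\le C_1\bg^2,\quad|M|\le C_1\bg\Lambda^2 .
\end{equation}
We set $\lambda_s=g_sZ_s$. The values at $s_+$ are the bare parameters.

Given a trajectory, the unknowns are an irrelevant sum of vertices $I_s$ of degree at most $n_s$, and a multiplier $\Xi_s$. The latter is a vertex of degree one plus a multiple of $e+e'$. Define
\begin{gather*}
U=\frac\lambda2\cV+I,\qquad\Sigma=M+(Z-Z_+)(e+e')+\Xi,\qquad\Delta=(1-\chi)(K_++\chi_J\Sigma)+\chi P,\\
G=\tilde\chi^2\chi_J\frac{1-\chi}{\Delta},\qquad S=\tilde\chi^2\chi_J\frac{P\,\partial_s\chi+\chi(1-\chi)\,\partial_sP}{\Delta^2},\\
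\sigma=\cL_SU_2,\qquad\mathcal F=\sum_{k\ge3}\cL_SU_k-\cT_S(U,U)+\cM_{G\sigma}U .
\end{gather*}
Let $\beta/2$ be the value at the origin of the vertex of shape $(2)$ of $\mathcal F$. The local part of $U$ contributes $\lambda(t(e)+t(e'))$ to $\sigma$, where
\[
t(e)=\sum_a\int\frac{d^2p}{(2\pi)^2}\,S(p,e,E_a).
\]
Put $t_1=\partial_et(0)$. The flow equation is
\begin{equation}\label{eq:flow}
\dot I=\sum_{k\le n_s}\mathcal F_k-\frac\beta2\cV,\qquad\dot\Xi=\sigma-\sigma(0)-\lambda t_1(e+e'),\qquad I_{s_+}=0,\quad\Xi_{s_+}=0 .
\end{equation}
It is solved from $s_+$ downwards. When $s$ reaches the integer $j-1$, the part of $I$ of degree $n_j$ is discarded. A trajectory is \emph{consistent} if
\begin{equation}\label{eq:cons}
\dot\lambda=\beta,\qquad\dot Z=\lambda t_1,\qquad\dot M=\sigma(0).
\end{equation}
In that case $\dot\Sigma=\sigma$, and $\dot U=\mathcal F$ up to the truncation. Finally put
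\[
\cR=K_++\chi_J\Sigma-p^2-Z(e+e').
\]

\begin{prop}\label{prop:flow}
One can fix $\eta$ and $C_1$ so that the following holds for all small $\eps$ and all $J$. There is a consistent trajectory with $g_0=-\eps$, $Z_0=1$ and $M_0=0$, which satisfies \eqref{eq:running}. The multipliers $S$ and $G$ are propagators of norm at most $C_0$, and
\begin{equation}\label{eq:bounds}
\|U\|_s\le3\eta,\qquad\|I_2\|_s+\|\cR/P\|_{\cA_s}+\|\sigma/P\|_{\cA_s}\le C\bg,\qquad\|P/\Delta\|_{\cA_s}\le C_0 .
\end{equation}
\end{prop}

We first consider an arbitrary trajectory. We work on an interval $[s_0,s_+]$ on which the solution exists and satisfies
\begin{equation}\label{eq:boot}
\|I\|_s^\circ\le\eta,\qquad\|\cR/P\|_{\cA_s}\le\eps^{1/2},
\end{equation}
and we improve these two bounds.

We have $\Delta=p_0^2+\Omega^2+(1-\chi)\cR$, with $\Omega^2=(1-\chi)(p_1^2+Z(e+e'))+\chi\Lambda^2$. On $\cB_s$ the ratio $\Omega^2/\Lambda^2$ is at least $7/16$, and it is uniformly smooth in the rescaled variables. The kernel of $(p_0^2+\Omega^2)^{-1}$ in time is $e^{-\Omega|u_0|}/2\Omega$. Hence $P/(p_0^2+\Omega^2)$ has norm at most $C_0$ in $\cA_s$, and by a Neumann series so has $P/\Delta$. Thus $S$ and $G$ are propagators of norm at most $C_0$. By Lemma \ref{lem:pc} and Lemma \ref{lem:taylor} below, \eqref{eq:flow} is a locally Lipschitz differential equation in a Banach space, continuous in $s$ between integers.

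\subsection{The two-point function}

The local term $\lambda\cV/2$ has norm at most $2\eta$, so $\|U\|_s\le3\eta$. By \eqref{eq:loop},
\begin{equation}\label{eq:sigma}
|\sigma|_s\le C\bg\Lambda^2,\qquad|\cL_SI_2|_s\le C\bg\Lambda^2\|I_2\|_s .
\end{equation}

\begin{lemma}\label{lem:taylor}
Let $v$ be a vertex of degree one which is even in $p$, and let $s\le r$. Then
\[
\|(v-v(0))/P_s\|_{\cA_s}\le C_0\,\Lambda_r^{-2}|v|_r .
\]
\end{lemma}

\begin{proof}
Consider $\Phi(\gamma)=(\cos(p\cdot u)e^{i\alpha e+i\beta e'}-1)/P_s\in\cA_s$. The even part of an atom, minus its value at the origin and divided by $P_s$, is a value of $\Phi$ or a first or second difference of $\Phi$. By \eqref{eq:diff} it suffices to bound $\Phi$ and its Lipschitz constant for $|\cdot|_r$ by $C_0\Lambda_r^{-2}(1+|\gamma|_r)^4$.

If $|\gamma|_s\ge1$, both are at most $C_0\Lambda_s^{-2}|\gamma|_s^4$. This is enough, because $|\gamma|_r\ge(\Lambda_r/\Lambda_s)|\gamma|_s$. Suppose now that $|\gamma|_s\le1$. Writing $\sin(p\cdot u)=p\cdot u\int_0^1\cos(\tau p\cdot u)d\tau$, we get
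\[
\Lambda_r^{-1}\|\partial_u\Phi\|\le C_0\frac{|u|}{\Lambda_r}\le C_0\frac{|\gamma|_r}{\Lambda_r^2},\qquad
N_r^{-1}\|\partial_{\alpha,\beta}\Phi\|\le C_0\frac{N_s}{N_r\Lambda_s^2}\le\frac{C_0}{\Lambda_r^2}.
\]
The last step uses that $\Lambda^2/N$ decreases. Since $\Phi(0)=0$, we also get $\|\Phi\|\le C_0\Lambda_r^{-2}(1+|\gamma|_r)^2$.
\end{proof}

Taking $r=s$ gives $\|\sigma/P\|_{\cA_s}\le C\bg$. So \eqref{eq:mult} applies to $m=G\sigma$ with $A=C\bg$.

Next we bound the irrelevant terms. For $k\le n_s$ we have $\rho^{-2}(1+k^3N^{-2})\le C\eps n^3\le\eps^{1/2}$. Write $\|I\|^+=\sum_kk\|I_k\|_s^\circ$. Lemma \ref{lem:pc} bounds the upper derivative of $\|I\|_s^\circ$, in the direction of decreasing $s$, by
\[
-\tfrac1{20}\|I\|^++(C_0\eta+C\eps^{1/2})(\|I\|^++\eta).
\]
We fix $\eta$ small and then take $\eps$ small. This expression is then at most $-\frac1{40}\|I\|_s^\circ+C_0\eta^2$. Discarding terms decreases the norm. Therefore $\|I\|_s^\circ\le C_0\eta^2\le\eta/2$.

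The tree does not contribute to degree two, so $\|\mathcal F_2\|_s\le C\bg$. By \eqref{eq:damp}, and since $\bg$ decreases with $s$,
\begin{equation}\label{eq:crude}
\|I_2\|_s\le C\bg,\qquad|\beta|\le C\bg^2Z .
\end{equation}
The constants in \eqref{eq:sigma} and \eqref{eq:crude} do not depend on $C_1$.

We return to the self-energy. The second equation of \eqref{eq:flow} reads
\[
\dot\Xi=\cL_SI_2-(\cL_SI_2)(0)+\lambda\big(\tilde t(e)+\tilde t(e')\big),\qquad\tilde t(e)=t(e)-t(0)-t_1e .
\]
At scale $r$ we have $t(e)=\int e^{i\alpha e}\hat t(d\alpha)$ with $\int(1+N_r|\alpha|)^4|\hat t|\le C_0N_r$. In particular $|t_1|\le C_0$. Moreover
\[
\|e^{i\alpha e}-1-i\alpha e\|_{\cA_s}\le C_0(N_s\alpha)^2(1+N_s|\alpha|)^2,
\]
so $\|\tilde t_r\|_{\cA_s}\le C_0N_s^2/N_r$. Combining this with Lemma \ref{lem:taylor}, \eqref{eq:sigma} and \eqref{eq:crude}, we obtain
\begin{equation}
\|\Xi_s/P_s\|_{\cA_s}\le C\int_s^{s_+}\big(\bg_r^2+\bg_re^{s-r}\big)dr\le C\bg_s .
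\end{equation}
Asymptotic freedom enters here, through the convergence of $\int\bg_r^2\,dr$. Finally
\[
\cR=\chi_J(M+\Xi)-(1-\chi_J)(Z-Z_+)(e+e').
\]
The last term vanishes on $\cB_s$ for $s\le J-2$. For larger $s$ we have $|Z-Z_+|\le C\bg Z$ by \eqref{eq:traj}. Hence $\|\cR/P\|_{\cA_s}\le C\bg$.

Both bounds in \eqref{eq:boot} hold strictly at $s_+$ and have been improved. So the solution exists on $[0,s_+]$ and satisfies \eqref{eq:bounds}, for every trajectory.

\subsection{The four-point function}

\begin{lemma}\label{lem:beta}
Put $\varrho_s=\bg_s+e^{-s}+\mathbf 1_{s>J-3}$. Then
\[
t_1=-\frac1{4\pi}+O(\varrho_s),\qquad\frac{\beta}{Zg^2}=-\frac1{2\pi}+O(\varrho_s).
\]
\end{lemma}

\begin{proof}
For $s>J-3$ this follows from \eqref{eq:crude} and $|t_1|\le C_0$. Fix $s\le J-3$. For $r$ near $s$ put
\begin{equation}\label{eq:G0}
Q_r=\frac{P_r\chi_r}{1-\chi_r},\qquad G_r^0=\frac1{p^2+Z_s(e+e')+Q_r},\qquad S_r^0=-\partial_rG_r^0 .
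\end{equation}
By \eqref{eq:traj} and \eqref{eq:bounds}, $S_r=(1+O(\bg_s))S_r^0$ for $e,e'\ge0$, as long as $r-s$ is bounded and $r\le J-2$. Also $S_s-\tilde\chi^2S_s^0$ is a propagator of norm $O(\bg)$. Both coefficients will be expressed through the bubble
\[
\mathsf b=\sum_a\int\frac{d^2p}{(2\pi)^2}\,2(G_s^0S_s^0)(p,0,E_a).
\]

\emph{The bubble.} We have $\partial_s=N\partial_N+(1-\bg/4\pi)\Lambda^2\partial_{\Lambda^2}$. Dropping $\bg$ here, and replacing the sum over $a$ by an integral, changes $Z\mathsf b$ by $O(\bg+1/N)$. Let $Q^{(\tau)}$ be $Q_s$ with $\Lambda^2$ and $N$ multiplied by $\tau$. With $z=Ze'$ and $\Theta$ large, what remains is
\[
-\partial_\tau\big|_{\tau=1}\int_{z\ge0,\ p_1^2+z\le\Theta}\frac{d^2p\,dz}{(2\pi)^2}\,\frac1{(p^2+z+Q^{(\tau)})^2}.
\]
By scaling, the integral depends only on $\Theta/\tau$. So we may replace $-\partial_\tau$ by $\Theta\partial_\Theta$. On the boundary $p_1^2+z=\Theta$ we have $Q=0$, and the result is $\Theta\cdot(\sqrt\Theta/\pi)\cdot(4\Theta^{3/2})^{-1}$. Hence $Z\mathsf b=1/4\pi+O(\varrho_s)$.

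\emph{The tadpole.} Near $e=0$, $Q$ does not depend on $e$. Thus $\partial_eS^0=-2ZG^0S^0$ there, and $t_1=-Z\mathsf b+O(\bg)$.

\emph{The coupling.} Since $G(0)=0$, only $\cL_SI_3$ contributes to $\beta$. By Lemma \ref{lem:pc} and \eqref{eq:bounds}, $\dot I_3=-\lambda^2\cT_S(\cV/2,\cV/2)$ up to a term of norm $O(\bg)$. By \eqref{eq:damp}, up to a term of norm $O(\bg)$,
\[
I_3=-\big\langle\psi\psi^*\psi,\Gamma\,\psi\psi^*\psi\big\rangle,\qquad\Gamma=\int_s^{s_+}\lambda_r^2S_r\,dr .
\]
The remainder contributes $O(\bg^3Z)$ to $\beta$. In the main term, a loop gives the shape $(2)$ only if it joins two adjacent slots. Four such pairs lie on one side of the line $\Gamma$. They give a multiple of $\Gamma(0)=0$ at the origin. The two other pairs give bubbles, so
\[
\frac\beta2=-2\sum_a\int\frac{d^2p}{(2\pi)^2}(S_s\Gamma)(p,0,E_a)+O(\bg^3Z).
\]
On the support of $S_s$ only $r\le s+1$ contributes to $\Gamma$, and $G^0_{s+1}=0$ there. Hence $\Gamma=\lambda_s^2(1+O(\bg))G_s^0$ in this integral, and $\beta=-2\lambda^2\mathsf b+O(\bg^3Z)$.
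\end{proof}

\subsection{The bare parameters}

To a trajectory we associate $(\hat g,\hat Z,\hat M)$, defined by
\[
-\frac1{\hat g_s}=\frac1\eps+\int_0^s\Big(t_1-\frac\beta{Zg^2}\Big)dr,\qquad\log\hat Z_s=-\int_0^s\hat g\,t_1\,dr,\qquad\hat M_s=-\int_0^s\sigma(0)\,dr .
\]
Lemma \ref{lem:beta} gives the first formula of \eqref{eq:running} for $\hat g$. Thus $\hat g_s=-\bg_s\big(1+O(\bg_s\log(2+\eps s))\big)$. We have
\[
\int_0^{s_+}\bg_r\big(\bg_r\log(2+\eps r)+\varrho_r\big)dr=O(\eps),\qquad\frac1{4\pi}\int_0^s\bg_r\,dr=\log\frac\eps{\bg_s}.
\]
This gives the second formula of \eqref{eq:running} for $\hat Z$. So the first two conditions in \eqref{eq:traj} hold for small $\eps$.

The last three conditions follow from \eqref{eq:sigma}, \eqref{eq:crude} and $|t_1|\le C_0$, with constants which do not depend on $C_1$. We fix $C_1\geq1$ larger than these constants. The closed bounded convex set of trajectories is then mapped into itself. The map is continuous in the uniform norm, by continuous dependence in \eqref{eq:flow}. Its image is uniformly Lipschitz. By Schauder's theorem it has a fixed point. Differentiating the three formulas at a fixed point gives \eqref{eq:cons}. This proves Proposition \ref{prop:flow}.\qed

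\section{Removal of the cut-offs}\label{sec:lim}

From now on we use the trajectory of Proposition \ref{prop:flow} and its bare parameters.

\subsection{A variational identity}

With $Q_s$ as in \eqref{eq:G0}, put $D_s=\chi_J/(K_++Q_s)$. On the modes, it decreases from $D_0=\chi_J/K_+$ to $D_{s_+}=0$. Let $B$ be a complex cylindrical Brownian motion, normalised by $\E|\langle F,B_s\rangle|^2=s\|F\|^2$. For an adapted drift $\mathsf u$ put
\[
\varphi_s=\int_0^s\dot D_r^{1/2}(dB_r+\mathsf u_r\,dr),\qquad\phi=\varphi_{s_+},\qquad\mathcal J=\E\Big[V(\phi)+\int_0^{s_+}\|\mathsf u_s\|^2ds\Big].
\]
Here $\|\mathsf u_s\|$ is the norm associated with $\langle\cdot,\cdot\rangle$. For $\mathsf u=0$ the field $\phi$ has law $\gamma_{J,L}$.

We use two standard facts \cite[Proposition 1 and Theorem 2]{Le}. They are stated there for finitely many components, and their proofs apply unchanged to countably many. First, the law of $B+\int\mathsf u$ has relative entropy at most $\E\int\|\mathsf u\|^2$ with respect to Wiener measure. Second, every measure which is absolutely continuous with respect to Wiener measure is such a law, with equality, for its F\"ollmer drift. By the Gibbs variational principle, $\mathcal J$ is therefore minimal for the F\"ollmer drift of the path measure proportional to $e^{-V(\phi)}$ times Wiener measure. We call this the \emph{true process}. For it, $\phi$ has law $\mu_{J,L}$.

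The modes of $\varphi_s$ lie in the support of $\chi_J\chi_s$. On these modes put
\[
T=(1+D\Sigma)^{-1}=\frac{(1-\chi)K_++\chi P}{\Delta}>0 .
\]
A direct computation gives $DT=G$ and $T^2\dot D=S$. Define
\[
\psi_s=T_s\varphi_s,\qquad\widetilde V_s(\varphi)=\langle\varphi,\Sigma T\varphi\rangle+U_s(T\varphi),\qquad w=\mathsf u+\dot D^{1/2}\,\bd\widetilde V_s(\varphi_s).
\]
Then $\psi_{s_+}=\phi$, and $\widetilde V_{s_+}$ is $V$ without the stabiliser. Since $\dot\Sigma=\sigma$, we have
\[
\dot T=-T^2(\dot D\Sigma+D\sigma),\qquad-\partial_s(\Sigma T)=T^2\sigma-(\Sigma T)^2\dot D .
\]
The first formula gives
\begin{equation}\label{eq:sde}
d\psi=\big(G\sigma\psi-S\,\bd U(\psi)\big)ds+S^{1/2}(dB+w\,ds),\qquad\psi_0=0 .
\end{equation}
The two formulas together give, up to a term independent of the field,
\begin{align*}
\partial_s\widetilde V+\cL^L_{\dot D}\widetilde V-\cT_{\dot D}(\widetilde V,\widetilde V)
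&=-\dot U-\langle\psi,\sigma\psi\rangle+\cL_S^LU-\cT_S(U,U)+\cM_{G\sigma}U\\
&=\sum_{k>n_s}\mathcal F_k+(\cL_S^L-\cL_S)U=:\cE_s .
\end{align*}

We apply It\^o's formula to $\widetilde V_s(\varphi_s)$ and complete the square. This is legitimate for the two processes we shall use, because their fields have all moments in H\"older norms of exponent less than $1/2$. For the true process this holds since its density with respect to Wiener measure is bounded. We obtain
\begin{equation}\label{eq:identity}
\mathcal J=\text{const}+\E\int_0^{s_+}\|w_s\|^2ds+L^2\sum_{j\ge1}Y_j+\E\,\cE,\qquad Y_j=L^{-2}\,\E\int_\T W_j .
\end{equation}
The constant does not depend on the drift. The error $\cE$ is $\int\cE_s(\psi_s)ds$ plus the terms discarded at the integers.

\begin{lemma}\label{lem:error}
Suppose that, for $1\le j\le s_+$ and $j-1\le s\le j$,
\begin{equation}\label{eq:apriori}
\tn{\psi_s}_{s,4n_j}\le CR\sqrt{N_s}\,(1+Y_{j+1})^{1/4n_j}.
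\end{equation}
If $L$ is large enough, depending on $J$ and $\eps$, then $L^{-2}\E|\cE|\le\eps^{n/2}(1+\sum_jY_j)$.
\end{lemma}

\begin{proof}
For $j-1<s\le j$ the terms $\mathcal F_k$ with $k>n_j$ come from the tree. They have degree less than $2n_j$, and total norm at most $Cn_j$ by \eqref{eq:tree}. The term discarded at $j-1$ has degree $n_j$ and norm at most $\eta$. By \eqref{eq:ev1}, their contribution is at most
\[
Cn_j\,\Lambda_j^2N_j^2\,R^2\,(C\eps R^2)^{n_j-1}(1+Y_{j+1})\le\eps^{n_j/2}(1+Y_{j+1}).
\]
The sum of $\eps^{n_j/2}$ over $j\geq1$ is at most $\eps^{n/2}/2$. The finite volume term contributes at most $L^{-4}(1+\sum_jY_j)$ times a constant which depends on $J$ and $\eps$.
\end{proof}

\subsection{Large fields}

\begin{lemma}\label{lem:true}
The true process satisfies \eqref{eq:apriori}.
\end{lemma}

\begin{proof}
By the definition of $W_j$,
\begin{equation}\label{eq:wall}
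\|\chi_j\phi\|_{4n_j}\le R\sqrt{N_j}\,Y_j^{1/4n_j}.
\end{equation}

We bound the time increments by Gaussian domination \cite{FSS}. Write $\phi=\chi_J^{1/2}\tilde\phi$. Then $\tilde\phi$ is a periodic path in a finite-dimensional space, with kinetic term $\int|\partial_{x_0}\tilde\phi|^2$ and a confining potential which is local in time. For $0\le t\le L$ and any vector $F$ of that space,
\begin{equation}\label{eq:gd}
\E\exp\big(2\,\mathrm{Re}\langle F,\tilde\phi(t)-\tilde\phi(0)\rangle\big)\le e^{t\|F\|^2}.
\end{equation}
To see this, discretise time with step $\tau$ and write the transfer operator as $\mathsf A^*\mathsf A$, where $\mathsf A$ contains half of the heat kernel and half of the potential. Inserting the exponential, times $e^{-t\|F\|^2}$, replaces $t/\tau$ of these factors by $\mathsf A^*\mathsf U\mathsf A$. Here $\mathsf U$ is the unitary translation by $\tau F$. By H\"older's inequality for traces, the modulus of the trace does not increase. Letting $\tau\to0$ gives \eqref{eq:gd}.

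It follows that the matrix elements of the time increments of $\chi_j\phi$, between unit vectors, are sub-Gaussian with constant $C_0(\Lambda_j|t|)^{1/2}$. We have $n_j\le C_0nN_j$ and $n\le R$. So \eqref{eq:wall} and the facts (b) and (c) give
\begin{equation}\label{eq:holder}
\tn{\chi_j\phi}_{j,4n_j}\le C_0R\sqrt{N_j}\,(1+Y_j)^{1/4n_j}.
\end{equation}

The density of the true process depends only on $\phi$. Conditionally on $\phi$, the field $\varphi_s$ therefore has the same law as under Wiener measure. It is Gaussian, with mean $(1-D_s/D_0)\phi$ and covariance $(D_0-D_s)D_s/D_0$. Multiplying by $T_s$, we find for $s\le j$
\[
\psi_s=\frac{\chi_sP_s}{\Delta_s}\,\chi_{j+1}\phi+\zeta',
\]
where $\zeta'$ is centred Gaussian with covariance $\chi_J\chi_s(1-\chi_s)P_s/\Delta_s^2\le C_0/P_s$. The norms at the scales $s\in[j-1,j]$ and $j+1$ are comparable. We conclude by \eqref{eq:bounds}, \eqref{eq:holder} and \eqref{eq:gauss}.
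\end{proof}

\begin{prop}\label{prop:small}
For $L$ large enough, depending on $J$ and $\eps$, the true process satisfies
\begin{equation}\label{eq:small}
L^{-2}\,\E\int_0^{s_+}\|w_s\|^2ds+\sum_{j\ge1}Y_j\le\eps^{n/20}.
\end{equation}
\end{prop}

\begin{proof}
We compare it with a trial process. Write $S=\Lambda^{-2}\mathsf a\,\bar{\mathsf h}\,\mathsf h$ as in \eqref{eq:prop}; on the modes $\mathsf a\ge0$. Put $F=\mathsf h\,\bd U(\psi)$. Let $F^c(x)$ be the radial projection of $F(x)$ onto the ball of radius $\Lambda^2\sqrt N$ for the operator norm. The trial process solves
\[
d\psi=\big(G\sigma\psi-\Lambda^{-2}\mathsf a\,\bar{\mathsf h}F^c\big)ds+S^{1/2}dB,\qquad\psi_0=0 .
\]
The drift is locally Lipschitz on $C^{1/4}(\T)$ and grows at most linearly. So there is a global adapted solution. It solves \eqref{eq:sde} with
\[
w=\Lambda^{-1}\mathsf a^{1/2}\,\frac{\bar{\mathsf h}}{|\mathsf h|}\,(F-F^c),
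\]
and this determines its drift $\mathsf u$.

Let $\zeta_s=\int_0^sS^{1/2}dB$. Applying \eqref{eq:gauss} on unit intervals of scales gives $\tn{\zeta_s}_{s,q}\le C(\sqrt{N_s}+(1+s)\sqrt q)$. By (a) and \eqref{eq:bounds},
\[
\tn{\psi_s}_{s,q}\le C\big(\sqrt{N_s}+(1+s)\sqrt q\big)+C\eps\int_0^s\tn{\psi_r}_{r,q}\,dr .
\]
Gronwall's lemma yields, for every $q\geq1$,
\begin{equation}\label{eq:trial}
\tn{\psi_s}_{s,q}\le C\big(\sqrt{N_s}+N_s^{1/4}\sqrt q\big).
\end{equation}
In particular \eqref{eq:apriori} holds.

The modes in the support of $\chi_j$ do not move after the scale $j+1$. Hence $\chi_j\phi=\chi_j\psi_{\min(j+1,s_+)}$, and \eqref{eq:trial} with $q=4n_j$ gives
\[
Y_j\le5N_j\,(Cn/R^2)^{2n_j}\le\eps^{n_j/15}.
\]
For $q=2n_s^2$, the right side of \eqref{eq:trial} is at most $Cn\sqrt N\le R\sqrt N$. So \eqref{eq:ev2} gives $\|F\|_{n_s}\le C\eps R^3\Lambda^2\sqrt N$. The matrices $F(x)$ have size at most $5N$. By Markov's inequality,
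\[
L^{-2}\,\E\|w_s\|^2\le C\Lambda^2N^2(C\eps R^3)^{n_s}\le\eps^{n_s/2}.
\]
With Lemma \ref{lem:error}, the trial process therefore has $\mathcal J-\text{const}\le3\eps^{n/15}L^2$.

The true process has a smaller or equal $\mathcal J$, and its $\sum_jY_j$ is finite. By \eqref{eq:identity} and Lemmas \ref{lem:error} and \ref{lem:true}, it satisfies
\[
L^{-2}\,\E\int\|w\|^2+(1-\eps^{n/2})\sum_jY_j\le4\eps^{n/15}.
\]
This implies \eqref{eq:small}.
\end{proof}

\subsection{The limit measure}

For each $J$ choose $L\ge J$ so that Proposition \ref{prop:small} holds. The measure $\mu_{J,L}$ is translation invariant. So \eqref{eq:holder} and \eqref{eq:small} bound the moments of $\chi_j\phi(x)$ and of its H\"older quotients, uniformly in $x$ and $J$. By Kolmogorov's criterion the laws of $\chi_j\phi$ are tight in the space of continuous functions on $\R^2$.

Let $F$ be a Schwartz test function and $q\geq1$. Decompose $F=\chi_{j_0}F+\sum_{j>j_0}(\chi_j-\chi_{j-1})F$, with $4n_{j_0}\ge q$. The bounds \eqref{eq:holder} grow polynomially in $N_j$, while the pieces of $F$ decrease rapidly. Hence the $L^q$ norm of $\phi(F)$ is bounded by a Schwartz seminorm of $F$, uniformly in $J$. The measures are therefore tight on $\mathcal S'(\R^4)$, and their moments are uniformly integrable.

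We choose a subsequence along which $\phi$ and all the $\chi_j\phi$ converge in law. By \eqref{eq:traj} we may assume that $g_s$ and $Z_s$ also converge, locally uniformly in $s$. The formulas \eqref{eq:running} pass to the limit.

The symmetries in the first item of Theorem \ref{thm:main} hold for $\mu_{J,L}$. This measure is the periodic Feynman--Kac measure of finitely many oscillators with a potential which is local in time. It is thus reflection positive for functions of the fields at times $0\le x_0\le L/2$. These properties pass to the limit, which proves the first item. The third item follows from \eqref{eq:small} and Fatou's lemma.

\subsection{Short distances}

It remains to prove \eqref{eq:two} and \eqref{eq:four}. We work with the true process, and constants may now depend on $K$ and the $h_i$. By Lemma \ref{lem:true} and \eqref{eq:small}, $\tn{\psi_r}_{r,4n_r}\le CR\sqrt{N_r}$ at every scale $r$. By \eqref{eq:ev2} and \eqref{eq:bounds},
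\begin{equation}\label{eq:forces}
\|G\sigma\psi\|_2+\|S\,\bd U\|_2\le C\bg R^3\sqrt N,\qquad\|S\,\bd I\|_2\le C\bg^2R^5\sqrt N .
\end{equation}
By \eqref{eq:small} and the Cauchy--Schwarz inequality, $\int_0^{s_+}\|S^{1/2}w\|_2\,dr\le C\eps^{n/40}$. This is less than $\bg_s^2\sqrt{N_s}$ for every $s$. Let again $\zeta_r=\int_0^rS^{1/2}dB$. It is Gaussian with covariance $c_r=\int_0^rS$. Equation \eqref{eq:sde} gives
\begin{equation}\label{eq:close}
\|\psi_r-\zeta_r\|_2\le C\bg_rR^3\sqrt{N_r}.
\end{equation}

Fix $s$. There is a constant $K'$ such that, on the modes which occur in \eqref{eq:two} and \eqref{eq:four}, $\chi_r=0$ for $r\le s-1$ and $\chi_r=1$ for $r\ge s+K'$. On these modes $\phi=\psi_{s+K'}$. Take $J\ge s+K'+3$. Comparing $S_r$ with $S_r^0$ as after \eqref{eq:G0}, we get on these modes
\begin{equation}\label{eq:cov}
c_{s+K'}=\frac{1+O(\bg_s)}{p^2+Z_s(e+e')}.
\end{equation}

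Each of the two observables is a single trace of smeared fields and of projections onto the sets $A_i$. We average it over the translations of $\T$. It can then be estimated by $CN$ times a product of norms $\|\cdot\|_q$. In the quadratic observable, \eqref{eq:close} allows us to replace $\psi$ by $\zeta$ with an error $O(\bg R^4N^2)$. With \eqref{eq:cov} this gives \eqref{eq:two}.

Let $\cO$ be the quartic observable and $\cO'$ its differential. Since $a\ne c$ and $b\ne d$, no two of its slots can be contracted. Hence $\cL^L_S\cO=0$, and It\^o's formula gives
\[
\E\,\cO(\phi)=\int_{\max(0,s-1)}^{s+K'}\E\,\cO'(\psi_r)\big[G\sigma\psi_r-\lambda_rS(\psi_r\psi_r^*\psi_r)-S\,\bd I+S^{1/2}w\big]\,dr .
\]
We have $\E|\cO'(\psi)[Y]|\le CN(R\sqrt N)^3\|Y\|_2$. So the last two terms contribute $O(\bg^2R^8N^3)$, by \eqref{eq:forces} and the bound on $w$. In the first two terms we replace $\psi_r$ by $\zeta_r$, and $\lambda_r$ by $\lambda_s$. The error is of the same order, by \eqref{eq:close} and $|\lambda|\Lambda^{-2}\le C\bg/N$.

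We are left with Gaussian expectations. The first one vanishes, because no contraction is possible. In the second one, the three slots of $\cO'$ must be contracted with the three slots of $\zeta\zeta^*\zeta$, and the indices allow exactly one pairing. The sum over the four choices of the differentiated slot is a total derivative:
\[
-\lambda_s\,\partial_r\sum_{a,b,c,d}\int_\T d^2x\,(c_{r,ab}h_1^s)(c_{r,cb}h_2^s)(c_{r,cd}h_3^s)(c_{r,ad}h_4^s).
\]
We integrate over $r$ and insert \eqref{eq:cov}, at the cost of a further error $O(\bg^2N^3)$. As $J,L\to\infty$, the sums over momenta converge to integrals. Since $R^8=\eps^{-1/5}$, we obtain \eqref{eq:four}. This completes the proof of Theorem \ref{thm:main}.\qed

\section{Conclusion}\label{sec:concl}

The degenerate Moyal space carries an interacting scalar quantum field with a positive Hamiltonian and no cut-off. Its short-distance behaviour is that of the just renormalisable action \eqref{eq:action}, on the asymptotically free side. Non-commutativity enters through the splitting estimate in \eqref{eq:loop}, which grows only linearly with the degree, and through the operator norm bound \eqref{eq:gauss}.

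Several questions remain open. We have not proved that the limit is independent of the subsequence, nor that the vacuum is unique and separated by a gap. We do not know whether the stabiliser can be chosen local and boost invariant in the commutative plane. We have also treated only the self-dual point.

The real field of \cite{GV} seems to behave differently. Its double-trace coupling $\kappa^2$ obeys at one loop an equation whose leading terms are $-\partial_s\kappa^2=c_1g-c_2\kappa^4$, with $c_1,c_2>0$. For $g<0$ this has no small solution over an infinite range of scales, an obstruction of the kind found in \cite{DKR}. This one-loop remark is not used above. It explains our choice of the complex field, for which that counterterm does not occur.

\begin{thebibliography}{99}\small
\bibitem{AD} M.~Aizenman and H.~Duminil-Copin, \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models}, Ann. Math. 194 (2021) 163.
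\bibitem{BG} N.~Barashkov and M.~Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. 169 (2020) 3339.
\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier, \emph{Stochastic dynamics and the Polchinski equation: an introduction}, arXiv:2307.07619.
\bibitem{DGMR} M.~Disertori, R.~Gurau, J.~Magnen and V.~Rivasseau, \emph{Vanishing of beta function of non commutative $\Phi^4_4$ theory to all orders}, Phys. Lett. B 649 (2007) 95.
\bibitem{Du} P.~Duch, \emph{Construction of Gross--Neveu model using Polchinski flow equation}, arXiv:2403.18562.
\bibitem{DKR} A.~Dymarsky, I.~R.~Klebanov and R.~Roiban, \emph{Perturbative search for fixed lines in large $N$ gauge theories}, JHEP 08 (2005) 011.
\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Commun. Math. Phys. 50 (1976) 79.
\bibitem{GK} K.~Gaw\c edzki and A.~Kupiainen, \emph{Non-trivial continuum limit of a $\phi^4_4$ model with negative coupling constant}, Nucl. Phys. B 257 (1985) 474.
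\bibitem{GJ} J.~Glimm and A.~Jaffe, \emph{Quantum physics: a functional integral point of view}, 2nd ed., Springer, 1987.
\bibitem{dG} A.~de Goursac, \emph{Renormalization of the commutative scalar theory with harmonic term to all orders}, arXiv:1207.6208.
\bibitem{GLLV} H.~Grosse, G.~Lechner, T.~Ludwig and R.~Verch, \emph{Wick rotation for quantum field theories on degenerate Moyal space(-time)}, arXiv:1111.6856.
\bibitem{GV} H.~Grosse and F.~Vignes-Tourneret, \emph{Quantum field theory on the degenerate Moyal space}, J. Noncommut. Geom. 4 (2010) 555, arXiv:0803.1035.
\bibitem{GWo} H.~Grosse and M.~Wohlgenannt, \emph{Degenerate noncommutativity}, arXiv:1201.5982.
\bibitem{GW1} H.~Grosse and R.~Wulkenhaar, \emph{Renormalisation of $\phi^4$-theory on noncommutative $\R^4$ in the matrix base}, Commun. Math. Phys. 256 (2005) 305.
\bibitem{GW2} H.~Grosse and R.~Wulkenhaar, \emph{Self-dual noncommutative $\phi^4$-theory in four dimensions is a non-perturbatively solvable and non-trivial quantum field theory}, Commun. Math. Phys. 329 (2014) 1069.
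\bibitem{GM} M.~Gubinelli and S.-J.~Meyer, \emph{The FBSDE approach to sine-Gordon up to $6\pi$}, arXiv:2401.13648.
\bibitem{GMS} A.~Guionnet and E.~Maurel-Segala, \emph{Combinatorial aspects of matrix models}, ALEA 1 (2006) 241.
\bibitem{tH} G.~'t Hooft, \emph{Rigorous construction of planar diagram field theories in four dimensional Euclidean space}, Commun. Math. Phys. 88 (1983) 1.
\bibitem{Le} J.~Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. H. Poincar\'e Probab. Stat. 49 (2013) 885, arXiv:1006.3028.
\bibitem{Po} J.~Polchinski, \emph{Renormalization and effective Lagrangians}, Nucl. Phys. B 231 (1984) 269.
\bibitem{Ri} V.~Rivasseau, \emph{Construction and Borel summability of planar 4-dimensional Euclidean field theory}, Commun. Math. Phys. 95 (1984) 445.
\bibitem{SWW} C.~Song, H.~Weber and R.~Wulkenhaar, \emph{Stochastic quantization of $\lambda\phi^4_2$-theory in 2-d Moyal space}, arXiv:2502.02355.
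\bibitem{Sy} K.~Symanzik, \emph{A field theory with computable large-momenta behaviour}, Lett. Nuovo Cim. 6 (1973) 77.
\bibitem{Ve} R.~Vershynin, \emph{High-dimensional probability}, Cambridge University Press, 2018.
\bibitem{Wa} Z.~Wang, \emph{Constructive renormalization of the 2-dimensional Grosse--Wulkenhaar model}, Ann. Henri Poincar\'e 19 (2018) 2435.
\bibitem{WW} Z.~Wang and S.~Wan, \emph{Renormalization of orientable non-commutative complex $\Phi^6_3$ model}, Ann. Henri Poincar\'e 9 (2008) 65.
\bibitem{We} C.~Wetterich, \emph{Exact evolution equation for the effective potential}, Phys. Lett. B 301 (1993) 90.
\end{thebibliography}

\end{document}
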